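\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{assumeP}{Assumption P}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\mean}{\operatorname*{mean}}
\newcommand{\cn}[1]{\| #1\|_{\mathcal{C}}}

\begin{document}

\title[Strong shocks for long-range interactions]{Shock profiles of arbitrary strength for the non cut-off Boltzmann equation and the Landau--Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional Boltzmann equation without angular cut-off has a planar shock profile at every Mach number greater than one. The result covers all inverse power potentials, hard and soft, and also the Landau equation with Coulomb interaction. For these equations, profiles were previously known only at small amplitude. Ours are nonnegative weak solutions, without renormalization or defect measure, which converge strongly to the two Rankine--Hugoniot Maxwellians. The known coercivity estimates for the collision operator require bounds on the local state of the gas which a steady flow does not provide. We replace them by an anisotropic moment inequality and an entropy production estimate that use only the conserved fluxes.
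\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The \emph{Boltzmann equation} $\partial_tf+v\cdot\nabla_xf=\Q(f,f)$ is meant to describe a gas where fluid mechanics fails, and the basic example of such a region is the interior of a strong shock wave. In the frame of a planar shock, the density $f(x,v)\ge0$ depends on $x\in\R$ and $v=(v_1,v_\perp)\in\R^3$. It solves
\begin{equation}\label{steady}
v_1\partial_xf=\Q(f,f)
\end{equation}
and tends to two different equilibria as $x\to\pm\infty$. Here
\begin{gather*}
\Q(f,f)(v)=\int_{\R^3}dv_*\int_{\sph}d\sigma\,B(v-v_*,\sigma)\,[f'f'_*-ff_*],\\
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\end{gather*}
Primes and stars indicate where a function is evaluated. We abbreviate
\[
z=v-v_*,\qquad F=ff_*,\qquad F'=f'f'_*,\qquad[\varphi]=\varphi'+\varphi'_*-\varphi-\varphi_* ,
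\]
and $\theta$ is the angle between $z$ and $\sigma$. The sphere with diameter $[v,v_*]$ is the \emph{collision sphere}, and it bounds the \emph{collision ball}.

\subsection*{The Collision Kernel}
We take $B=|z|^\gamma b(\cos\theta)$, with $b$ supported in $0\le\theta\le\pi/2$ as usual, under two hypotheses.
\begin{itemize}
\item For some $s\in(0,1)$ and $c_b>0$,
\begin{equation}\label{kerb}
c_b\,\theta^{-1-2s}\le\sin\theta\;b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},\qquad0<\theta\le\pi/2 .
\end{equation}
\item The exponent $\gamma$ satisfies
\begin{equation}\label{kerg}
-1-2s<\gamma\le1 .
\end{equation}
\end{itemize}
The potential $r^{-(p-1)}$ gives $\gamma=(p-5)/(p-1)$ and $s=1/(p-1)$, so every $p>2$ is included.

For the Coulomb potential, $p=2$, one uses instead the \emph{Landau operator}
\begin{equation}\label{landau}
\Q(f,f)=\nabla_v\cdot\int_{\R^3}dv_*\,|z|^{-1}\Pi\,(\nabla-\nabla_*)F ,
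\end{equation}
where $\Pi$ is the orthogonal projection onto $z^\perp$. We call this the \emph{Coulomb case} and assign to it $\gamma=-3$ and $s=1$.

In the Boltzmann case the entropy production and the weak form of $\Q$ are
\[
D(f)=\frac14\iiint B\,(F'-F)\log\frac{F'}F,\qquad
\ang{\Q(f,f),\varphi}=-\frac14\iiint B\,(F'-F)[\varphi].
\]
In the Coulomb case they are
\begin{gather*}
D(f)=2\iint|z|^{-1}\big|\Pi(\nabla-\nabla_*)\sqrt F\big|^2,\\
\ang{\Q(f,f),\varphi}=-\iint|z|^{-1}\sqrt F\;\Pi(\nabla-\nabla_*)\sqrt F\cdot(\nabla\varphi-\nabla\varphi_*).
\end{gather*}
As observed by Villani \cite{V98}, the weak forms converge absolutely for $\varphi\in C_c^2$ when $D(f)$ and $\iint F|z|^{\gamma+4}$ are finite; see \eqref{Hbound}. Write $\rho=\int f\,dv$. A \emph{weak solution} of \eqref{steady} is a function $f\ge0$ such that $\rho$, $D(f)$ and $\iint F|z|^{\gamma+4}$ are locally integrable in $x$, and
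\[
\iint v_1f\,\partial_x\varphi\,dv\,dx+\int\ang{\Q(f,f),\varphi}\,dx=0\qquad\text{for all }\varphi\in C_c^\infty(\R\times\R^3).
\]

We call a function \emph{axisymmetric} if it is invariant under rotations of $v$ about the $v_1$ axis. The axisymmetric Maxwellians, and the fluxes of mass, momentum and energy, are
\[
M(\rho,u,T)=\frac{\rho\,e^{-|v-ue_1|^2/2T}}{(2\pi T)^{3/2}},\qquad
\J(f)=(J,P,E)=\int v_1\,(1,v_1,|v|^2)\,f\,dv .
\]
Fix an arbitrary supersonic state $M_-=M(\rho_-,u_-,T_-)$, meaning that $u_->\sqrt{5T_-/3}$. Exactly one other such Maxwellian $M_+=M(\rho_+,u_+,T_+)$ has the fluxes $\J_-=\J(M_-)$. It is denser than $M_-$, and its specific entropy $S=\log(T^{3/2}/\rho)$ is larger. We use the weight $\ang v=\sqrt{1+|v|^2}$.

\begin{theorem}\label{thmB}
(Shock profiles) Assume \eqref{kerb} and \eqref{kerg}. For every supersonic $M_-$ there is an axisymmetric weak solution $f$ of \eqref{steady} with the following properties.
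\begin{enumerate}
\item[(i)] All velocity moments of $f$ are locally integrable in $x$, $\J(f(x))=\J_-$ for almost every $x$, and $0<\int_\R D(f)\,dx<\infty$.
\item[(ii)] For every $k\ge0$,
\[
\lim_{y\to\pm\infty}\int_y^{y+1}dx\int_{\R^3}dv\,\ang v^k\,|f-M_\pm|=0 .
\]
\item[(iii)] $f>0$ almost everywhere, and $\int_\R D(f)\,dx\le\rho_-u_-(S_+-S_-)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmL}
(The Coulomb case) For every supersonic $M_-$, equation \eqref{steady} with the operator \eqref{landau} has an axisymmetric weak solution satisfying (i) and (ii).
\end{theorem}

These are existence theorems. We do not prove that the profiles are smooth, unique or stable, and we obtain no rate in (ii).

The only pointwise information available in a steady flow is the value of the fluxes. They give no upper bound on the density, the transverse energy or the entropy. Since $J^2\le\rho P$ and $E^2\le P\int|v|^4f$, they do give the following.

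\begin{assumeP}
The function $f\ge0$ is integrable and axisymmetric, and
\[
\int v_1^2f\,dv\le C_0,\qquad\int f\,dv\ge C_0^{-1},\qquad\int|v|^4f\,dv\ge C_0^{-1}.
\]
\end{assumeP}

Our estimates rest on this assumption. The moment inequality of Section \ref{sec:mom} leads to local $L^1_x$ bounds for
\[
\mathcal{T}_k(f)=\rho\int_{|v|\ge1/2}|v|^kf\,dv .
\]
The angular singularity then gives a superlinear bound on the density.

\begin{theorem}\label{thmD}
(Entropy production) Let $0<\alpha<\min\{s,1-\gamma_+/2\}$, where $\gamma_+=\max\{\gamma,0\}$. There are $k$ and $C$, depending only on $\alpha$, $C_0$ and the kernel, such that Assumption P implies
\[
\rho^{1+\alpha}\le C+D(f)+\mathcal{T}_k(f).
\]
This holds in both the Boltzmann and the Coulomb case.
\end{theorem}

We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the kernel, on $M_-$ and on the fixed parameters of the statement at hand. If also $B\lesssim A$, we write $A\approx B$. Constants do not depend on the parameters $\e$ and $L$ introduced below, except that $C_\e$ may depend on $\e$.

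\subsection{Historical remarks}
Navier--Stokes shock profiles of any strength were constructed by Gilbarg \cite{Gi}, and the kinetic study of strong shocks goes back to the approximation of Mott-Smith \cite{MS}. Small-amplitude Boltzmann profiles were constructed for cut-off kernels by Nicolaenko and Thurber \cite{NT} and by Caflisch and Nicolaenko \cite{CN}. See also Liu and Yu \cite{LY}, M\'etivier and Zumbrun \cite{MZ}, and, for mixtures and soft cut-off potentials, Duan, Li and Zhang \cite{DLZ}.

The results closest to ours are those of Albritton, Bedrossian and Novack \cite{ABN} for the Landau equation and of Wynter \cite{W} for non cut-off hard potentials. Both construct smooth profiles, for Mach numbers close to one, by perturbing a Navier--Stokes profile. The large-amplitude problem is singled out as open in \cite{PZ,ABN}. It was solved for the Broadwell model \cite{Ca} and for kinetic models of scalar conservation laws \cite{Go,CS}.

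The long-range operator is understood through its coercivity. Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW} showed that $D(f)$ controls $\sqrt f$ in $H^s_{\rm loc}$. This led to renormalized solutions, with a defect measure, of the Cauchy problem \cite{AV}. Gressman and Strain \cite{GS}, whose paper is our starting point, found the sharp anisotropic form of this estimate for functions far from equilibrium. Their constants depend on an upper bound for weighted masses and on a lower bound for the mass outside tubes. The later estimates of Chaker and Silvestre \cite{ChS} and the regularity theory of Imbert and Silvestre \cite{IS} assume bounds on mass, energy and entropy. None of these is known a priori inside a shock.

There is a second obstacle when $\gamma<1$. A particle of speed $|v|$ travels a distance of order $|v|^{1-\gamma}$ before it is deflected by an angle of order one. Fast particles could therefore carry a fixed part of the energy flux across the whole shock and disappear in a limit.

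We borrow several ideas. Prescribing the mass in a slab while freeing a factor in the boundary data is a device of Arkeryd and Nouri \cite{AN}. Large profiles for scalar models were obtained from slab problems in \cite{Go,CS}. The relative entropy flux is a standard tool for half-space problems \cite{BGS}. Our moment inequality descends from Povzner's \cite{Po}. It treats small relative velocities through the entropy production, as in \cite{V98,CCL}, and the resulting error is absorbed by a weight like Alinhac's ghost weight \cite{Al}. Cercignani \cite{Ce} used the entropy production to control nearly transverse collisions in one space dimension. The smoothing of the iterated gain term goes back to Carleman \cite{Car}; see also \cite{Ab}.

\subsection{Outline of the article}
Section \ref{sec:trunc} introduces bounded kernels which approximate both operators. Section \ref{sec:mom} proves the moment inequality, using a test function with a ridge along the plane $v_1=0$. Section \ref{sec:ent} proves Theorem \ref{thmD} and a compactness lemma. In Section \ref{sec:slab} we solve the truncated equation in a long slab, with the downstream data as one of the unknowns. In Section \ref{sec:limit} we show that these solutions are close to $M_-$ on one half of the slab and to $M_+$ on the other, and we extract the profile. The Appendix contains two classical computations.

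\subsection{Truncated kernels}\label{sec:trunc}
For $0<\e\le1/4$ let $B_\e=\Phi_\e(|z|)\,b_\e$, where
\[
\Phi_\e(r)=\min\Big\{r^\gamma,\frac{r^2}\e,\frac1{\e r}\Big\},\qquad
b_\e=\begin{cases}b\,\ind_{\theta\ge\e}&\text{(Boltzmann)},\\ c_\e\,\e^{-4}\ind_{\theta\le\e}&\text{(Coulomb)}.\end{cases}
\]
The constant $c_\e\approx1$ is fixed by $\int\theta^2b_\e\,d\sigma=16$. Let $\Q_\e$ and $D_\e$ be the Boltzmann operator and the entropy production with kernel $B_\e$. The value $\e=0$ refers to the original Boltzmann or Landau operator, with $\Phi_0(r)=r^\gamma$. Setting $\gamma_*=\min\{\gamma,-1\}\ge-3$, we have
\begin{equation}\label{Phi}
\Phi_\e(1)=1,\qquad r^{-\gamma_*}\Phi_\e\text{ is nondecreasing},\qquad r^{-2}\Phi_\e\text{ is nonincreasing}.
\end{equation}
In particular $\Phi_\e(r)\ge\min\{r^2,r^{-3}\}$.

Write $\sigma=\cos\theta\,z/|z|+\sin\theta\,\omega$, with $\omega$ on the unit circle of $z^\perp$. Then
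\begin{equation}\label{xi}
\xi:=v'-v=v_*-v_*'=-z\sin^2\tfrac\theta2+\tfrac12|z|\sin\theta\;\omega ,
\end{equation}
and Taylor's formula gives
\begin{multline}\label{taylor}
\mean_\omega\,[\varphi]=-\sin^2\tfrac\theta2\;z\cdot(\nabla\varphi-\nabla\varphi_*)\\
+\mean_\omega\int_0^1(1-u)\big(\nabla^2\varphi(v+u\xi)+\nabla^2\varphi(v_*-u\xi)\big)(\xi,\xi)\,du .
\end{multline}
Put $\A\varphi=\int b_\e[\varphi]\,d\sigma$, and let $\|\cdot\|$ be the supremum over the collision ball. Then
\begin{equation}\label{Abound}
|\A\varphi|\lesssim|z|^2\|\nabla^2\varphi\|,\qquad|[\varphi]|\lesssim\theta|z|^2\|\nabla^2\varphi\| .
\end{equation}
In the Coulomb case \eqref{taylor} also gives
\begin{equation}\label{graz}
\begin{gathered}
\A\varphi=\LL\varphi+O\big(\e|z|^2(\|\nabla^2\varphi\|+|z|\|\nabla^3\varphi\|)\big),\\
\LL\varphi:=|z|^2\,\Pi:(\nabla^2\varphi+\nabla^2\varphi_*)-4z\cdot(\nabla\varphi-\nabla\varphi_*).
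\end{gathered}
\end{equation}

Let $0\le\chi\le1$ be a function of $|z|$, $v+v_*$ and $\theta$. Let $\ang{\Q_\e(f,f),\varphi}_\chi$ be the weak form with $\chi$ inserted in the integrand. Since $4(\sqrt{F'}-\sqrt F)^2\le(F'-F)\log(F'/F)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Hbound}
|\ang{\Q_\e(f,f),\varphi}_\chi|\lesssim D_\e(f)^{1/2}\Big(\iiint\chi B_\e\,\theta^2|z|^4\|\nabla^2\varphi\|^2F\Big)^{1/2}.
\end{equation}
When $\chi B_\e$ is bounded, the pre-post collisional change of variables gives
\begin{equation}\label{maxwell}
\ang{\Q_\e(f,f),\varphi}_\chi=\frac12\iiint\chi B_\e F[\varphi].
\end{equation}
For the Landau operator itself we take $\chi=\chi(|z|)$. Then \eqref{Hbound} holds with $|z|^{-3}$ in place of $\int B_\e\theta^2d\sigma$. If $\chi$ has compact support in $(0,\infty)$, integration by parts on the collision spheres gives \eqref{maxwell} with right side $\frac12\iint\chi|z|^{-3}F\LL\varphi$.

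\section{The anisotropic moment inequality}\label{sec:mom}

Povzner's argument shows that a convex function of the energy decreases when a fast particle meets a slow one. Its error term comes from collisions of two fast particles. Assumption P makes these rare unless both velocities are close to the plane $v_1=0$. We build a test function which also decreases in that case.

\subsection{The test function}
Let $\mathcal W_K$ be the class of positive $w\in C^3(0,\infty)$ with
\[
rw'\ge7w,\qquad r^j|w^{(j)}|\le Kw\quad(j=1,2,3).
\]
Put $W=w\Phi_\e$. By \eqref{Phi}, $W(r)/r^4$ is nondecreasing and $W(2r)\lesssim W(r)$. Let $R=(|v|^2+|v_*|^2)^{1/2}$, and let $\Av$ be the average over rotations of $v_*$ about the axis.

\begin{lemma}\label{test}
Given $K$, there are $\beta,\delta,t_0,\e_0\in(0,1/4]$, $c>0$ and a smooth function $h:[-1,1]\to[-1/4,1/4]$ with the following property. If $w\in\mathcal W_K$, $|t|\le t_0$ and $0<\e\le\e_0$, then
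\begin{equation}\label{psi}
\psi(v)=w(|v|)\Big(1-h\Big(\frac{v_1}{|v|}\Big)+t\,\frac{v_1}{\ang v}\Big)
\end{equation}
satisfies $\Av\big(\Phi_\e(|z|)\A\psi\big)\le-cW(R)$ on the set
\[
\mathcal G=\big\{\min(|v|,|v_*|)\le\beta R\big\}\cup\big\{|v_1|+|v_{*1}|<\delta R\big\}.
\]
\end{lemma}

\begin{proof}
The function $\Phi_\e\A\psi$ is symmetric in $(v,v_*)$ and invariant under simultaneous rotations about the axis, so we may assume $|v|\ge|v_*|$. The class $\mathcal W_K$ is invariant under $w\mapsto w(R\,\cdot)/w(R)$, so we rescale to $R=1$ and $w(1)=1$. The kinetic factor becomes $\bar\Phi=\Phi_\e(R\,\cdot)/\Phi_\e(R)$, which still satisfies \eqref{Phi}. The collision ball now lies in the unit ball, where $r^K\le w(r)\le r^7$.

We take $h=\eta h_\delta$ with $\eta$ small and
\[
h_\delta(y)=(\delta^2+y^2)^s\quad\text{(Boltzmann)},\qquad h_\delta(y)=-y^2\log(\delta^2+y^2)\quad\text{(Coulomb)}.
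\]
Thus $\psi=\psi_0-\eta\psi_1+t\psi_2$, where $\psi_0=w(|v|)$ and $\psi_1=w(|v|)h_\delta(v_1/|v|)$. Both $\psi_0$ and $\psi_2$ are bounded in $C^3$ of the unit ball, uniformly in the rescaling. We call $\{|v_1|+|v_{*1}|<\delta\}$ the \emph{wedge}, and put $\ell=\log(1/\delta)$. The constants in Steps 1--3 do not depend on $\delta$.

\emph{Step 1: the radial part.} If $v_*=0$, then
\[
[\psi_0]=w(\cos\tfrac\theta2)+w(\sin\tfrac\theta2)-1\le\cos^4\tfrac\theta2+\sin^4\tfrac\theta2-1=-\tfrac12\sin^2\theta .
\]
By \eqref{taylor}, $\theta^{-2}\mean_\omega[\psi_0]$ is Lipschitz in $(v,v_*)$ on $|z|\ge1/2$, uniformly in $\theta$. Hence there are $\beta$ and $c_0>0$ such that
\begin{equation}\label{rad}
\A\psi_0\le-c_0\qquad\text{if }|v_*|\le\beta .
\end{equation}

\emph{Step 2: the ridge, Boltzmann case.} We claim that for $\delta$ small and $\e\le\delta$,
\begin{equation}\label{ridgeB}
\A\psi_1\ge-C|z|^{2s}+c\,\ell\,\ind_{\rm wedge}\ind_{|z|\ge1/2}.
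\end{equation}
Let $\zeta(v)=(\delta^2|v|^2+v_1^2)^{1/2}$, a $2$-Lipschitz function. Since $\psi_1=w|v|^{-2s}\zeta^{2s}$, we have $\psi_1\ge0$ and $|\nabla^j\psi_1|\lesssim\zeta^{2s-j}$ for $j\le2$. If $\zeta(v)$ or $\zeta(v_*)$ exceeds $8|z|$, then $\zeta\ge|z|$ on the collision ball, and \eqref{Abound} gives $|\A\psi_1|\lesssim|z|^{2s}$.

Otherwise we treat the two particles separately. Put $\zeta=\zeta(v)$ and $\theta_0=\zeta/(4|z|)$. For $\theta\le\theta_0$, \eqref{xi} gives
\[
\big|\mean_\omega\psi_1(v')-\psi_1(v)\big|\lesssim\big(\zeta^{2s-1}|z|+\zeta^{2s-2}|z|^2\big)\theta^2\lesssim\zeta^{2s-2}|z|^2\theta^2 .
\]
For $\theta>\theta_0$ we use $\psi_1(v)\lesssim\zeta^{2s}$. By \eqref{kerb},
\[
\int b_\e\big(\psi_1(v')-\psi_1(v)\big)d\sigma\ge-C|z|^{2s}+\int_{\theta>\theta_0}b_\e\,\psi_1(v')\,d\sigma ,
\]
and likewise for $v_*$. The last integral is nonnegative.

In the wedge, with $|z|\ge1/2$, we have $\theta_0\le\delta$, and $|\omega_1|\ge1/2$ on at least half of the circle. For those $\omega$ and for $C\delta\le\theta\le1/2$, \eqref{xi} gives $|v_1'|\gtrsim\theta$ and $|v'|\ge1/3$. So $\psi_1(v')\gtrsim\theta^{2s}$, and the last integral is at least $c\int_{C\delta}^{1/2}d\theta/\theta$. This proves \eqref{ridgeB}.

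\emph{Step 3: the ridge, Coulomb case.} Here $h_\delta$ and $h_\delta'$ are bounded, and $h_\delta''=-2\log(\delta^2+y^2)+O(1)$. So $|\nabla\psi_1|\le C$ and $\nabla^2\psi_1\ge-C$ on the unit ball. Moreover
\[
\nabla^2\psi_1=4\ell\,w|v|^{-2}\,e_1\otimes e_1+O(1)\qquad\text{where }|v|\ge\tfrac12,\ |v_1|\le\delta .
\]
In the wedge it follows that $|z\cdot(\nabla\psi_1-\nabla\psi_{1*})|\lesssim|z|^2+\ell z_1^2$. Indeed, use the gradient bound if $|z|\ge1/10$, and otherwise integrate the Hessian along $[v,v_*]$. Note also that $|z|^2\Pi_{11}=|z|^2-z_1^2$. For $\e$ small in terms of $\delta$, \eqref{graz} therefore gives
\begin{equation}\label{ridgeL}
\A\psi_1\ge-C\ \text{ everywhere},\qquad\A\psi_1\ge(c\ell-C)|z|^2-C\ell z_1^2\ \text{ in the wedge}.
\end{equation}

\emph{Step 4: the constants.} By \eqref{rad}, \eqref{ridgeB} and \eqref{ridgeL} we can fix $\eta$ and $t_0$, independently of $\delta$, so that $|h|\le1/4$ and $\A\psi\le-c_0/2$ when $|v_*|\le\beta$. There $\bar\Phi(|z|)\approx1$, so the first part of $\mathcal G$ is done.

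In the wedge $|v_\perp|\ge1/2$. Parametrize the rotations by the angle $\phi\in[-\pi,\pi]$ between $v_\perp$ and $v_{*\perp}$. Then $|z|\ge\frac12|\sin\phi|$, and $|z|\ge\frac12$ for $|\phi|\ge\pi/2$. In the Boltzmann case, \eqref{Abound}, \eqref{ridgeB} and $\bar\Phi(|z|)\lesssim|z|^{\gamma_*}$ give
\[
\Av(\bar\Phi\A\psi)\le C\Av|z|^{\gamma_*+2s}-c\eta\ell\le C-c\eta\ell ,
\]
because $\gamma_*+2s>-1$. This is at most $-1$ for small $\delta$.

In the Coulomb case, \eqref{Abound} and \eqref{ridgeL} give $\A\psi\le-c\eta\ell\,(|z|^2-C_1^2z_1^2)$ for small $\delta$, with $C_1$ independent of $\delta$. It remains to show that $H=\bar\Phi(|z|)(|z|^2-C_1^2z_1^2)$ satisfies $\Av H\gtrsim1$. The angles $|\phi|\ge\pi/2$ contribute such an amount, so we may suppose that $H<0$ for some $\phi$. The circles swept out by $v$ and $v_*$ are then within distance $C_1\delta$ of each other.

Put $m=(C_1\delta)^3\bar\Phi(C_1\delta)$, and recall that $r^3\bar\Phi$ is nondecreasing and that $z_1$ does not depend on $\phi$. The angles with $H<0$ satisfy $|z_1|\le|z|<C_1|z_1|$. They have measure $O(|z_1|)$, and on them $H\ge-Cm/|z_1|$. So they contribute at least $-Cm$. For $C_2\delta\le|\phi|\le1$, with $C_2$ large, we have $2C_1\delta\le|z|\lesssim|\phi|$ and hence $H\gtrsim m/|\phi|$. These angles contribute at least $cm\log(1/C_2\delta)$, which exceeds $Cm$ for small $\delta$.
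\end{proof}

\subsection{The main moment inequality}
Note that $w/2\le\psi\le2w$. In the integrals below, $w$ and $W$ are evaluated at $|v|$.

\begin{proposition}\label{povzner}
In the setting of Lemma \ref{test}, let $f\ge0$ be axisymmetric, with $\rho>0$ and all moments finite. With $P=\int v_1^2f$,
\[
\ang{\Q_\e(f,f),\psi}\le-c\rho\int fW+CP\int fW\frac{\ang v}{|v|^2}+C\frac{D_\e(f)}\rho\int fw\frac{v_1^2}{|v|^2}.
\]
\end{proposition}

\begin{proof}
By \eqref{maxwell} the left side is $\frac12\iint F\Phi_\e\A\psi$. Both $F$ and $\mathcal G$ are invariant under rotations of $v_*$. By Lemma \ref{test}, the contribution of $\mathcal G$ is at most
\[
-c\iint_{\mathcal G}FW(R)\le-c\rho\int fW+c\iint_{\mathcal G^c}FW(R).
\]
On $\mathcal G^c$ we have $|v|\approx|v_*|\approx R\lesssim|v_1|+|v_{*1}|$, so
\begin{equation}\label{badset}
\iint_{\mathcal G^c}FW(R)\ang R\lesssim P\int fW\frac{\ang v}{|v|^2}.
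\end{equation}
Let $\mathcal N$ be the part of $\mathcal G^c$ where $|z|\le\delta R/(2\ang R)$. On $\mathcal G^c\setminus\mathcal N$, \eqref{Phi} and \eqref{Abound} give
\[
\Phi_\e(|z|)|\A\psi|\lesssim W(R)R/|z|\lesssim W(R)\ang R ,
\]
and \eqref{badset} applies.

Since $|v_1|+|v_{*1}|=\max\{|v_1+v_{*1}|,|z_1|\}$, we have
\[
\mathcal N=\big\{|v_1+v_{*1}|\ge\delta R,\ |z|\le\delta R/(2\ang R)\big\}.
\]
This set is determined by $v+v_*$ and $|z|$, so we may use \eqref{Hbound} with $\chi=\ind_{\mathcal N}$. On $\mathcal N$ we have $|v_1|\approx|v_{*1}|\approx R$, and
\[
\Phi_\e(|z|)|z|^4\|\nabla^2\psi\|^2\lesssim\Phi_\e(R)w(R)^2\lesssim W(|v|)\,w(|v_*|)\frac{v_{*1}^2}{|v_*|^2}.
\]
The contribution of $\mathcal N$ is thus at most
\[
C\,D_\e(f)^{1/2}\Big(\int fW\Big)^{1/2}\Big(\int fw\frac{v_1^2}{|v|^2}\Big)^{1/2}.
\]
Young's inequality finishes the proof.
\end{proof}

\section{Entropy production estimates}\label{sec:ent}

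In this section $f=f(v)$, and $\e=0$ is allowed. As in \cite{GS}, we use the singularity one dyadic range of angles at a time. Here it is applied to the two-particle function $\sqrt F$, which avoids any hypothesis on the collision partner.

\subsection{Estimates on a single range of angles}
For $0<\vt\le1$ let $\Sigma_\vt=\{\sigma:\vt/2\le\theta\le\vt\}$, a set of area comparable to $\vt^2$, and put
\[
e_\vt(v,v_*)=\mean_{\sigma\in\Sigma_\vt}\big(\sqrt{F'}-\sqrt F\big)^2 .
\]

\begin{lemma}\label{ring}
If $\vt\in[2\e,1]$ is a positive function of $|z|$, then $\iint\Phi_\e\vt^{-2s}e_\vt\lesssim D_\e(f)$.
\end{lemma}

\begin{proof}
In the Boltzmann case $b_\e\gtrsim\vt^{-2-2s}$ on $\Sigma_\vt$, and the claim is immediate.

In the Coulomb case fix $v+v_*$ and $|z|$, and regard $\sqrt F$ as a function of $z/|z|\in\sph$. Let $I(t)$ be its mean square increment over pairs of points at distance $t$. Cutting a geodesic into $n$ equal pieces gives $I(t)\le n^2I(t/n)$. For $\e>0$ take $n=\lceil\vt/\e\rceil$, so that $t/n\in[\e/4,\e]$ when $t\in[\vt/2,\vt]$. Then
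\[
\vt^{-2}\mean_{[\vt/2,\vt]}I\lesssim\e^{-2}\mean_{[\e/4,\e]}I\lesssim\int b_\e I(\theta)\,d\sigma .
\]
For $\e=0$ use $I(t)\lesssim t^2\int_{\sph}|\nabla_{\sph}\sqrt F|^2$ and $\nabla_{\sph}=\frac12|z|\Pi(\nabla-\nabla_*)$. Now multiply by $\Phi_\e$ and integrate over the spheres.
\end{proof}

Suppose that $v',v_*'\in\Omega$ for at least half of the $\sigma\in\Sigma_\vt$. Since $F\le2F'+2(\sqrt{F'}-\sqrt F)^2$,
\begin{equation}\label{half}
F\le4\mean_{\sigma\in\Sigma_\vt}\big(F\ind_{\Omega\times\Omega}\big)'+4e_\vt .
\end{equation}
The operation $G\mapsto\mean_{\Sigma_\vt}G'$ preserves integrals against functions of $|z|$.

\begin{lemma}\label{pairs}
For $0<r<r'$ and positive $\vt\in[2\e,1]$,
\[
\iint_{r\le|z|\le r'}F\lesssim\frac{P^2}{r^4\vt^8}+\frac{\vt^{2s}D_\e(f)}{\min_{[r,r']}\Phi_\e},\qquad P=\int v_1^2f .
\]
\end{lemma}

\begin{proof}
When $\sigma$ is uniform on $\sph$, each of $v_1'$ and $v_{*1}'$ is uniform on an interval of length $|z|$. So for $|z|\ge r$, \eqref{half} holds with $\Omega=\{|v_1|\ge cr\vt^2\}$ and $c$ small. Use $\int_\Omega f\le P(cr\vt^2)^{-2}$ and Lemma \ref{ring}.
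\end{proof}

In particular, under Assumption P,
\begin{equation}\label{shell}
\iint_{r\le|z|\le2r}F\lesssim\min\Big\{\rho^2,\ r^{-4}+\frac{D_\e(f)}{\Phi_\e(r)}\Big\}.
\end{equation}

\subsection{The bound on the density}
Theorem \ref{thmD} is the case $\e=0$ of \eqref{dens} below.

\begin{proposition}\label{density}
Let $\alpha$ be as in Theorem \ref{thmD}, and put $X=\min\{\rho,1/\e\}$. There are $k$ and $C$ such that, for all small $\e\ge0$, Assumption P implies
\begin{equation}\label{dens}
\rho X^\alpha\le C+D_\e(f)+\mathcal{T}_k(f).
\end{equation}
If also $2+2\alpha+\gamma>0$, then for some $c>0$ and all $r\le1$,
\begin{equation}\label{smallz}
\iint_{|z|\le r}F\,\Phi_\e|z|^4\lesssim r^c\big(\rho X^\alpha+D_\e(f)\big).
\end{equation}
\end{proposition}

\begin{proof}
Write $D=D_\e(f)$. Fix $\tau>0$ with $\alpha+9\tau<s$, and $k$ with $(k-4)\tau>\alpha$. It suffices to show that $D+\mathcal{T}_k\le\rho X^\alpha$ forces $X$ to be bounded, since then $\rho$ is bounded for small $\e$. Assume this inequality, and let $o(\cdot)$ refer to $X\to\infty$. Put
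\[
Z=\iint F|z|^4<\infty,\qquad\lambda=X^{\tau-1/2},\qquad R_0=X^\tau .
\]
The mean velocity $\bar u$ lies on the axis, so $\rho|\bar u|^2\le C_0$. By Jensen's inequality,
\begin{equation}\label{Zlow}
Z\ge\rho\int f|v-\bar u|^4\ge\frac\rho8\int f|v|^4-\rho^2|\bar u|^4\ge\frac\rho{8C_0}-C_0^2 .
\end{equation}
We will contradict this by proving $Z=o(\rho)$.

First, most of the mass lies in one small ball. On $[\lambda,1]$ we have $\Phi_\e\ge\lambda^{\gamma_+}$, because $\lambda^2\ge\e$. Lemma \ref{pairs} with $\vt=1$ gives
\[
\iint_{|z|\ge\lambda}F\lesssim\lambda^{-4}+\lambda^{-\gamma_+}D+\mathcal{T}_k\lesssim X^{2-4\tau}+\rho X^{\alpha+\gamma_+/2}=o(\rho^2).
\]
Hence there is a ball of radius $\lambda$ whose complement $\Omega$ satisfies $\int_\Omega f=o(\rho)$.

Next, grazing collisions move particles out of this ball. For $C_1\lambda\le|z|\le R_0$ take $\vt=C_1\lambda/|z|$, which lies in $[X^{-1/2},1]\subset[2\e,1]$. The directions $\sigma$ for which $v'$ or $v'_*$ falls in the ball have area $O(\vt^2/C_1^2)$. So \eqref{half} holds if $C_1$ is large. In this range $|z|^4\vt^{2s}/\Phi_\e\lesssim\lambda^{2s}R_0^7$, and Lemma \ref{ring} gives
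\[
\iint_{C_1\lambda\le|z|\le R_0}F|z|^4\lesssim\iint_{\Omega\times\Omega}F|z|^4+\lambda^{2s}R_0^7D .
\]
The first term on the right is $\lesssim\int_\Omega f\int f|v-\bar u|^4=o(Z)$, by the first inequality of \eqref{Zlow}. The second is at most $\rho X^{\alpha-s+9\tau}=o(\rho)$.

Summing \eqref{shell} over dyadic $r\lesssim\lambda$, we find
\[
\iint_{|z|\le C_1\lambda}F|z|^4\lesssim\sum_r\big(\min\{\rho^2r^4,1\}+r^2D\big)\lesssim\rho^{1/2}+\lambda^2D=o(\rho).
\]
Finally $\iint_{|z|\ge R_0}F|z|^4\lesssim R_0^{4-k}\mathcal{T}_k=o(\rho)$. Thus $Z=o(\rho)$, and \eqref{dens} follows.

By \eqref{shell}, a dyadic shell of radius $r\le1$ contributes to \eqref{smallz} at most a constant times $\min\{\rho^2r^4,1\}\Phi_\e(r)+r^4D$. If $\rho\le1/\e$, the first term is at most $(\rho r^2)^{1+\alpha}r^\gamma$. If $\rho>1/\e$, it is at most $r^2/\e\le\rho r^2$. Summing over the shells proves \eqref{smallz}.
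\end{proof}

From now on we fix an $\alpha$ with $2+2\alpha+\gamma>0$. One exists because $\gamma+2s\ge-1$.

\subsection{Compactness in velocity}
Let $G(f,g)=\iint|z|f'g'_*\,d\sigma\,dv_*$, with $\sigma$ ranging over all of $\sph$. For $g\ge0$ put
\[
\cn g=\sup_v\int\frac{g(w)}{|v-w|}\,dw+\sup_{e\in\sph}\operatorname*{ess\,sup}_{t\in\R}\int_{w\cdot e=t}g .
\]
We use Carleman's bounds, which are proved in the Appendix:
\begin{equation}\label{carl}
\cn{G(f,f)}\lesssim\|f\|_{L^1}^2,\qquad\|G(g,g)\|_{L^\infty}\lesssim\cn g^2 .
\end{equation}
We also use two published results.
\begin{itemize}
\item If a kernel is a smooth function of $(|z|,\theta)$ with compact support in $(0,\infty)\times(0,\pi)$, its gain operator satisfies $\|\Q^+(g,g)\|_{H^1}\lesssim\|g\|_{L^1}\|g\|_{L^2}$ (Lions \cite{Li}).
\item A nonzero $f\ge0$ with finite mass and energy, such that $F'=F$ almost everywhere, is a Maxwellian (see \cite{Li,V02}).
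\end{itemize}
The small constant $\delta_0>0$ below is fixed in the Appendix. It ensures in particular that $JE>P^2$ whenever $|\J-\J_-|\le2\delta_0$.

\begin{lemma}\label{compactv}
Let $f\ge0$ be axisymmetric, with $\int\ang v^4f\le A$ and $|\J(f)-\J_-|\le2\delta_0$. There is $\Lambda=\Lambda(A)\ge1$ such that, for positive $\vt_1,\vt_2\in[2\e,1]$,
\begin{equation}\label{equi}
\int\big(f-\Lambda\vt_1^{-4}\vt_2^{-2}\big)_+\le\Lambda\big(\vt_1^s\vt_2^{-2}+\vt_2^s\big)D_\e(f)^{1/2}.
\end{equation}
Let $f_j$ be a sequence of such functions, and let $\e_j\to0$. If $D_{\e_j}(f_j)$ is bounded, then $(f_j)$ is weakly precompact in $L^1$. If $D_{\e_j}(f_j)\to0$, then a subsequence converges in $L^1$ to a Maxwellian.
\end{lemma}

\begin{proof}
There is $r_0=r_0(A)>0$ such that every ball of radius $r_0$ leaves mass at least $r_0$ outside. Otherwise a sequence of such functions would converge, together with its fluxes, to a multiple of a Dirac mass on the axis. Such a measure has $JE=P^2$.

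Let $G_0$ be defined like $G$, with $\ind_{|z|>r_0}$ in place of $|z|$. It is bounded from $L^1\times L^1$ to $L^1$, and $G_0\le G/r_0$. Integrating \eqref{half}, with $\Omega=\R^3$, over $\{v_*:|z|>r_0\}$ gives
\begin{equation}\label{once}
f\le C\vt^{-2}G_0(f,f)+\mathcal E_\vt,\qquad\|\mathcal E_\vt\|_{L^1}\lesssim\iint_{|z|>r_0}e_\vt\lesssim\vt^sD_\e(f)^{1/2}.
\end{equation}
The last step uses Cauchy--Schwarz, Lemma \ref{ring} and $\iint_{|z|>r_0}e_\vt/\Phi_\e\lesssim\iint F\ang z^3\lesssim1$.

Put $g=\min\{f,C\vt_1^{-2}G_0(f,f)\}$. Then $\|f-g\|_{L^1}\lesssim\vt_1^sD_\e(f)^{1/2}$, and $G_0(g,g)\lesssim\vt_1^{-4}$ by \eqref{carl}. Now use \eqref{once} with $\vt=\vt_2$, and replace $G_0(f,f)$ by $G_0(g,g)$ at the cost of $C\|f-g\|_{L^1}$ in $L^1$. This proves \eqref{equi}. Choosing first $\vt_2$ and then $\vt_1$ small shows that $(f_j)$ is uniformly integrable. It is also tight, hence weakly precompact.

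Suppose that $D_{\e_j}(f_j)\to0$. Then $g_j=\min\{f_j,\Lambda\}$ is bounded in $L^2$, and $f_j-g_j\to0$ in $L^1$. For large $R_1$ take a kernel $0\le\hat B\le1$ as in Lions' theorem, supported in $1/2\le\theta\le1$ and equal to one for $r_0\le|z|\le2R_1$, $2/3\le\theta\le3/4$. The frequencies $\hat\nu_j=\iint\hat Bf_{j*}$ are equicontinuous, and bounded below on $|v|\le R_1$. Lemma \ref{ring} shows that $\iiint\hat B|F_j'-F_j|\to0$. Therefore $\hat\nu_jf_j-\hat\Q^+(g_j,g_j)\to0$ in $L^1$.

By Lions' theorem $(f_j)$ is precompact in $L^1(|v|\le R_1)$, and hence in $L^1(\R^3)$. By Fatou's lemma any limit has $e_\vt=0$ for every $\vt$. So $F$ is constant on almost every collision sphere, and the limit is a Maxwellian.
\end{proof}

\section{The problem in a slab}\label{sec:slab}

For $L\ge1$ put $a(v)=v_1+L^{-4}\operatorname{sgn}v_1$. Fix $q_0>1$ so large that
\begin{equation}\label{q0}
q_0\int_{v_1<0}v_1^2M_->\int v_1^2M_-+\delta_0 .
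\end{equation}
For $\e>0$ and $q\in[1,q_0]$ we consider
\begin{equation}\label{slab}
\begin{gathered}
a(v)\,\partial_xf=\Q_\e(f,f)\quad\text{on }[0,Y],\\
f(0,v)=M_-\ \ (v_1>0),\qquad f(Y,v)=qM_-\ \ (v_1<0).
\end{gathered}
\end{equation}

\subsection{Local moment bounds}
The next estimate is uniform in the length of the slab. It is what prevents the loss of energy flux to fast particles.

\begin{proposition}\label{moments}
Let $f$ solve \eqref{slab}, with each moment bounded in $x$. Suppose that Assumption P holds at every $x$, and that $\int_0^YD_\e(f)\,dx\le D_0$. Then for each $k$ and all $\e\le\e_0(k)$,
\[
\sup_y\int_{[y,y+1]\cap[0,Y]}\mathcal{T}_k(f)\,dx\le C_k ,
\]
with $C_k$ independent of $Y$, $L$, $\e$ and $q$.
\end{proposition}

\begin{proof}
Fix $y$ and $n=\max\{k+3,7\}$. Define $\psi(x,v)$ by \eqref{psi}, with
\[
w(x,r)=\frac{r^{n+10}}{r^{10}+1+(x-y)^2},\qquad t(x)=-\frac{t_0}{D_0}\int_0^xD_\e(f).
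\]
The weights $w(x,\cdot)$ lie in a single class $\mathcal W_K$. They satisfy $w\le r^n$ and $|\partial_xw|\lesssim w\ang r^{-5}$. Since $\Phi_\e(r)\ge\min\{r^2,r^{-3}\}$ and $av_1\ge v_1^2$,
\[
a\,\partial_x\psi\le CW\frac{\ang v}{|v|^2}-\frac{t_0}{D_0}D_\e(f)\,w\frac{v_1^2}{\ang v}.
\]
Combining this with Proposition \ref{povzner} and Assumption P, we obtain
\[
\frac d{dx}\int a\psi f\le\int fW\Big(C\frac{\ang v}{|v|^2}-c\rho\Big)+D_\e(f)\int fv_1^2\,w\Big(\frac C{|v|^2}-\frac c{\ang v}\Big).
\]
In the last integral the factor after $fv_1^2$ is negative for large $|v|$ and bounded above elsewhere. So that term is at most $CD_\e(f)$.

Since $\rho\gtrsim1$, we have $C\ang v|v|^{-2}\le c\rho/2$ for $|v|\ge V:=C'\rho^{-1/2}$, and $V\lesssim1$. Because $W/r^4$ is nondecreasing,
\[
\int_{|v|\le V}fW\frac{\ang v}{|v|^2}\lesssim\rho\,\frac{W(V)}{V^2}\lesssim\frac{W(V)}{V^4}\lesssim\frac1{1+(x-y)^2}.
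\]
Therefore
\[
\frac d{dx}\int a\psi f+\frac c2\,\rho\int fW\lesssim\frac1{1+(x-y)^2}+D_\e(f).
\]
Integrate over $[0,Y]$. The outgoing boundary terms have the good sign, since $\psi\ge0$. The incoming ones are bounded by a moment of $q_0M_-$. Finally $W\gtrsim|v|^{n-3}$ for $|x-y|\le1$ and $|v|\ge1/2$.
\end{proof}

\subsection{Choosing the downstream data}
For $q=1$ the solution of \eqref{slab} is $M_-$, while for $q=q_0$ its momentum flux is too large. We stop at an intermediate value. Put $\rho_m=(\rho_-+\rho_+)/2$, and for functions on $[0,L]\times\R^3$ define
\begin{gather*}
\J^a(f)=\int a\,(1,v_1,|v|^2)f(0,v)\,dv,\qquad\Psi^a(f)=\int a\Big(f\log\frac f{M_-}-f+M_-\Big)dv,\\
\Theta(f)=\max\Big\{\frac{|\J^a(f)-\J_-|}{\delta_0},\ \frac{L^{-1}\int_0^L\rho\,dx-\rho_-}{\rho_m-\rho_-}\Big\}.
\end{gather*}

\begin{proposition}\label{exist}
There are $C_0$ and $D_0$, depending only on $M_-$, with the following property. For small $\e>0$ and $L\ge L(\e)$, problem \eqref{slab} with $Y=L$ has a solution $f\ge0$, for some $q\in[1,q_0]$, such that:
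\begin{enumerate}
\item[(a)] $\Theta(f)=1$, and $\int a(1,v_1,|v|^2)f\,dv$ does not depend on $x$;
\item[(b)] $\Psi^a(f)\le0$, $\frac d{dx}\Psi^a(f)=-D_\e(f)$ and $\int_0^LD_\e(f)\le D_0$;
\item[(c)] each moment of $f$ is bounded, and Assumption P holds at every $x$;
\item[(d)] $\int\ang v^3f\,dv\le L^3$ and $f\le L^{30}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed point.} Write $\Q_\e(g,g)=\Q_\e^+(g,g)-\nu_gg$. For $g=g(x,v)\ge0$ put
\[
m_g(x)=\int\ang v^3g\,dv,\qquad\kappa_g(x)=\min\{1,L^6/m_g^2\}.
\]
Given $(g,q)$, let $f$ solve the linear equation $a\partial_xf+\kappa_g\nu_gf=\kappa_g\Q_\e^+(g,g)$ on $[0,L]$, with the boundary data of \eqref{slab}. Duhamel's formula gives
\begin{equation}\label{duh}
0\le f(x,v)\le q_0M_-+\frac1{|a(v)|}\int_0^L\kappa_g\Q_\e^+(g,g)(y,v)\,dy .
\end{equation}
We have $|a|\ge L^{-4}$ and $\Q_\e^+\le C_\e G$. Since $B_\e\le C_\e\ang z^{-1}$ and $\ang v\lesssim\ang z\ang{v_*}$, we also have
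\begin{equation}\label{gainmom}
\int\ang v^{k+1}\Q_\e^+(g,g)\le C_{\e,k}\int\ang v^kg\int\ang vg .
\end{equation}
With \eqref{carl}, it follows that
\begin{equation}\label{inv}
\int\ang v^4f\,dv+\cn{f(x)}\le C_\e L^{11}
\end{equation}
for every $g$. If $g$ satisfies \eqref{inv}, then \eqref{carl} also gives $f\le C_\e L^{27}$. The equation then bounds $\|\partial_xf\|_{L^1_v}$ by a constant depending only on $\e$ and $L$.

Let $\mathcal K$ be the convex set of nonnegative axisymmetric functions obeying these three bounds. By the Dunford--Pettis and Arzel\`a--Ascoli theorems, it is compact and metrizable in $C([0,L];L^1_{\rm weak})$. If $g_n\to g$ in $\mathcal K$, then $\kappa_{g_n}$ and $\nu_{g_n}$ converge pointwise and boundedly. Also $\Q_\e^+(g_n,g_n)$ converges weakly in $L^1_v$ at each $x$, and $\Theta(g_n)\to\Theta(g)$.

Let $\pi$ be the nearest point projection onto $[1,q_0]$. By Duhamel's formula, the map
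\[
(g,q)\longmapsto\big(f,\ \pi(q+1-\Theta(g))\big)
\]
is continuous from $\mathcal K\times[1,q_0]$ to itself. The Schauder--Tychonoff theorem gives a fixed point $(f,q)$. It solves $a\partial_xf=\kappa\Q_\e(f,f)$, with $\kappa=\kappa_f$.

\emph{Step 2: entropy, and the value of $\Theta$.} By \eqref{duh}, \eqref{gainmom} and induction, each moment of $f$ is bounded. Moreover $f$ is bounded, and is bounded below by a multiple of $M_-$. So $|\log f|\le C_{\e,L}\ang v^2$, and the conservation laws and the $H$-theorem follow from Fubini's theorem. The fluxes in (a) are constant, and $\frac d{dx}\Psi^a=-\kappa D_\e(f)$. The integrand of $\Psi^a$ has the sign of $v_1$. Hence
\[
\Psi^a\big|_{x=0}\le0,\qquad\Psi^a\big|_{x=L}\ge-(q\log q-q+1)\int_{v_1<0}|a|M_-\ge-D_0 .
\]
If $q=1$, then $D_\e(f)=0$ almost everywhere. So $f$ is independent of $x$ and equals $M_-$, and $\Theta(f)<1$ for large $L$. If $q=q_0$, then $\Theta(f)>1$ by \eqref{q0}, evaluating the momentum flux at $x=L$. Both contradict $q=\pi(q+1-\Theta(f))$. Thus $1<q<q_0$ and $\Theta(f)=1$.

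\emph{Step 3: $\kappa\equiv1$.} Since $v_1'$ is uniformly distributed on an interval of length $|z|$,
\[
\int\frac{B_\e\,d\sigma}{|a(v')|}\le C_\e\frac{\Phi_\e(|z|)}{|z|}\log(1+L^4|z|)\le C_\e\min\{|z|,1\}\log L .
\]
By \eqref{duh}, the number $\bar m=\sup_xm_f$ therefore satisfies
\begin{equation}\label{mbar}
\bar m\le C+C_\e\log L\int_0^L\kappa\,\Gamma\,dx,\qquad\Gamma=\iint F\min\{|z|,1\}\ang v^3 .
\end{equation}
Since $\kappa\Gamma\le L^6$, we get $\bar m\le L^8$ for large $L$. Hence $\int a^2f\le2\int av_1f+2L^{-8}\rho\lesssim1$. Together with $|\J^a(f)-\J_-|\le\delta_0$ and Cauchy--Schwarz, this gives Assumption P, with $C_0$ depending only on $M_-$.

In the variable $\int_0^x\kappa$, the function $f$ solves \eqref{slab} with some $Y\le L$, and its total entropy production is at most $D_0$. Propositions \ref{moments} and \ref{density} give
\[
\int_0^L\kappa\,\big(\rho+\mathcal{T}_3+D_\e\big)\,dx\lesssim L .
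\]
Summing \eqref{shell} over dyadic $r\le1$,
\[
\Gamma\lesssim\mathcal{T}_3+\sum_r\min\{\rho^2r,\ r^{-3}+D_\e/r\}\lesssim\mathcal{T}_3+\rho^{3/2}+\rho D_\e^{1/2}\lesssim\mathcal{T}_3+\bar m^{1/2}(\rho+D_\e).
\]
Now \eqref{mbar} yields $\bar m\le C_\e(1+\bar m^{1/2})L\log L$. So $\bar m\le L^3$ for large $L$, and $\kappa\equiv1$.
\end{proof}

\section{The completion of Theorems \ref{thmB} and \ref{thmL}}\label{sec:limit}

Choose $\e_j\to0$ and $L_j\ge L(\e_j)$ with $L_j\to\infty$. Let $f_j$ be given by Proposition \ref{exist}. Write $\rho_j$, $D_j$ and $\Psi_j$ for its density, entropy production and relative entropy flux $\Psi^a$. Propositions \ref{moments} and \ref{density} give, for each $k$ and all $j\ge j(k)$,
\begin{equation}\label{local}
\sup_{0\le y\le L_j-1}\int_y^{y+1}\Big(\mathcal{T}_k(f_j)+\rho_j\min\{\rho_j,1/\e_j\}^\alpha\Big)dx\le C_k .
\end{equation}
In particular, for $j\ge j(A)$ the set $\{\rho_j>A\}$ carries mass $O(A^{-\alpha})$ per unit length. By (d), $\J(f_j(x))=\J^a(f_j)+O(1/L_j)$. After passing to a subsequence, these fluxes converge uniformly in $x$ to a vector $\J_\infty$ with $|\J_\infty-\J_-|\le\delta_0$.

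\subsection{The bulk of the slab}
Let $\Psi$ be defined like $\Psi^a$, with $v_1$ in place of $a$. Call $x$ \emph{$A$-typical} for $f_j$ if $\rho_j+\mathcal{T}_4(f_j)\le A$ and $D_j\le A/L_j$ at $x$. The points which are not $A$-typical have measure $O(L_j/A)$.

\begin{lemma}\label{bulk}
If $x_j$ is $A$-typical for $f_j$, then along a subsequence $f_j(x_j)$ converges in $L^1$ to an axisymmetric Maxwellian $M$. Moreover $\J(M)=\J_\infty$ and $\Psi_j(x_j)\to\Psi(M)$.
\end{lemma}

\begin{proof}
By Lemma \ref{compactv} and the bound on the fourth moment, $g_j=f_j(x_j)$ converges along a subsequence to a Maxwellian $M\le\Lambda$, almost everywhere and in $L^1(\ang v^3dv)$. It remains to treat $\int ag_j\log g_j$.

Where $g_j\le2\Lambda$ we have $|g_j\log g_j|\lesssim\ang vg_j+e^{-|v|/2}$, and Vitali's theorem applies. On the remaining set, (d), Cauchy--Schwarz and \eqref{equi} with $\vt_1=\vt_2=1$ give
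\[
\int_{g_j>2\Lambda}|a|\,g_j\log g_j\lesssim\log L_j\,\Big(\int(g_j-\Lambda)_+\Big)^{1/2}\lesssim L_j^{-1/4}\log L_j\to0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{step}
We have $\J_\infty=\J_-$. The functions $\rho_j(L_j\,\cdot)$ converge in $L^1(0,1)$ to $\rho_-\ind_{(0,1/2)}+\rho_+\ind_{(1/2,1)}$, and
\begin{equation}\label{total}
\int_{L_j/8}^{7L_j/8}D_j\,dx\to\rho_-u_-(S_+-S_-).
\end{equation}
\end{proposition}

\begin{proof}
Since $\Theta(f_j)=1$, the mean of $\rho_j$ is at most $\rho_m$. So the set where $\rho_j\le(\rho_m+\rho_+)/2$ fills a fixed fraction of the slab. For large $A$ it contains an $A$-typical point $x_j$. The Maxwellian given by Lemma \ref{bulk} has fluxes $\J_\infty$, density at most $(\rho_m+\rho_+)/2$, and $\Psi\le0$. By \eqref{select} in the Appendix it is $M_-$. Hence $\J_\infty=\J_-$.

For large $j$, the equation $\Theta(f_j)=1$ now forces the mean of $\rho_j$ to equal $\rho_m$. Lemma \ref{bulk} shows that, uniformly over $A$-typical points, the pair $(\rho_j,\Psi_j)$ approaches the set
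\[
\{(\rho_-,0),\ (\rho_+,\Psi(M_+))\}.
\]
Let $A\to\infty$ slowly. We obtain sets $I_j^-$ and $I_j^+$ on which $(\rho_j,\Psi_j)$ converges uniformly to the first and the second of these points. Their complement has measure $o(L_j)$, and by \eqref{local} it carries mass $o(L_j)$.

Since the mean density is $\rho_m$, each $I_j^\pm$ has measure $L_j/2+o(L_j)$. The function $\Psi_j$ is nonincreasing, and $\Psi(M_+)=-\rho_-u_-(S_+-S_-)<0$. So $I_j^-$ lies to the left of $I_j^+$. This gives the limit of $\rho_j(L_j\,\cdot)$. It also gives $\Psi_j(L_j/8)\to0$ and $\Psi_j(7L_j/8)\to\Psi(M_+)$, which is \eqref{total}.
\end{proof}

\subsection{Limits of translates}
Let $\mathcal S$ be the class of axisymmetric weak solutions of \eqref{steady} on $\R$ such that $\J(f)=\J_-$ almost everywhere, $\int_\R D(f)<\infty$, and $\sup_y\int_y^{y+1}\mathcal{T}_k(f)<\infty$ for every $k$.

\begin{proposition}\label{limits}
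Let $g_j=f_j(\cdot+y_j)$, with $L_j/6\le y_j\le5L_j/6$ and $j$ running over any subsequence. Alternatively, let $g_j$ be translates of one element of $\mathcal S$, with $\e_j=0$ and $a=v_1$.
\begin{enumerate}
\item[(a)] A subsequence converges to some $f\in\mathcal S$, weakly in $L^1(I\times\R^3)$ for each bounded interval $I$. Along it, $\int_ID(f)\le C\liminf\int_ID_{\e_j}(g_j)$, with $C=1$ in the Boltzmann case.
\item[(b)] If $\int_ID_{\e_j}(g_j)\to0$, then either $f\equiv M_-$ on $I$ or $f\equiv M_+$ on $I$. Moreover $\int_I\int\ang v^k|g_j-f|\to0$ along a subsequence, for every $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases \eqref{local} holds for $g_j$. So all moments are bounded in $L^1(I)$. By \eqref{smallz}, so is $\iint g_jg_{j*}\Phi_{\e_j}|z|^4$.

\emph{Step 1: weak compactness.} At the points where the density, $\mathcal{T}_4$ and $D_{\e_j}$ are at most $A$, we have \eqref{equi} with a fixed $\Lambda$. The other points of $I$ have measure $O(1/A)$, and by \eqref{local} their mass tends to zero as $j\to\infty$ and then $A\to\infty$. Thus $(g_j)$ is uniformly integrable and tight on $I\times\R^3$. Let $f$ be a weak limit.

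\emph{Step 2: velocity averages.} If $\varphi\in C_c^\infty(\R^3\setminus\{v_1=0\})$, then
\[
\frac d{dx}\int\varphi g_j\,dv=\ang{\Q_{\e_j}(g_j,g_j),\varphi/a},
\]
which is bounded in $L^1(I)$ by \eqref{Hbound}. Hence $\int\varphi g_j\,dv\to\int\varphi f\,dv$ in $L^1(I)$. Uniform integrability and the moment bounds extend this to every measurable $\varphi$ of polynomial growth.

Along a subsequence, for almost every $x$, $g_j(x)$ therefore converges narrowly to $f(x)$, together with all moments and all $\mathcal{T}_k$. In particular $\J(f)=\J_-$, and Fatou's lemma bounds $\int_y^{y+1}\mathcal{T}_k(f)$.

\emph{Step 3: entropy production.} Fix such an $x$ at which $\liminf D_{\e_j}(g_j)$ is finite. Along a subsequence attaining it, $g_j(x)\to f(x)$ weakly in $L^1$, by Lemma \ref{compactv}. So $g_jg_{j*}\to F$ and $g_j'g_{j*}'\to F'$ weakly in $L^1$.

In the Boltzmann case the integrand of $D$ is jointly convex in $(F,F')$. Restrict it to $\theta\ge\tau$ and $\tau\le|z|\le1/\tau$, pass to the limit, and let $\tau\to0$. This gives $D(f)\le\liminf D_{\e_j}(g_j)$.

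In the Coulomb case the same argument, with Lemma \ref{ring}, gives
\[
\vt^{-2}\iint|z|^{-3}e_\vt\lesssim\liminf D_{\e_j}(g_j)\qquad\text{for every }0<\vt\le1,
\]
where $e_\vt$ is formed from $f$. Let $\vt\to0$. The characterization of $H^1(\sph)$ by difference quotients yields $D(f)\lesssim\liminf D_{\e_j}(g_j)$.

Fatou's lemma in $x$ now gives the inequality in (a). By Proposition \ref{density} with $\e=0$, $\iint F|z|^{\gamma+4}$ is locally integrable.

\emph{Step 4: the equation.} Let $\chi(|z|)$ be a continuous cut-off, equal to one on $[2\tau,1/(2\tau)]$ and supported in $[\tau,1/\tau]$. In the Boltzmann case multiply it by $\ind_{\theta\ge\tau}$. Fix $\varphi\in C_c^\infty(I\times\R^3)$.

By \eqref{Hbound}, the part of the weak form containing $1-\chi$ tends to zero in $L^1(I)$ as $\tau\to0$, both for $f$ and uniformly for $g_j$ with $j$ large. Indeed, small angles give a factor $\tau^{2-2s}$ inside the square root, small $|z|$ are controlled by \eqref{smallz}, and large $|z|$ by $\mathcal{T}_6$.

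By \eqref{maxwell}, the part containing $\chi$ equals $\iint g_jg_{j*}\,k_j(x,v,v_*)$, with $k_j$ supported in $\tau\le|z|\le1/\tau$. The functions $k_j$ converge uniformly to the bounded continuous function which plays the same role for $f$. In the Coulomb case this follows from \eqref{graz}. By Step 2, the integrals converge for almost every $x$. By Lemma \ref{pairs}, for each $\vt$ and all large $j$ they are bounded by
\[
C_\tau\big(\vt^{-8}+\vt^{2s}D_{\e_j}(g_j)\big).
\]
So they are uniformly integrable on $I$, and they converge in $L^1(I)$. The transport term converges by Step 1. Hence $f\in\mathcal S$.

\emph{Step 5: proof of (b).} Along a subsequence, $D_{\e_j}(g_j)\to0$ almost everywhere on $I$. By Lemma \ref{compactv}, $g_j(x)\to f(x)$ in $L^1$, and $f(x)$ is a Maxwellian with fluxes $\J_-$. Thus $f(x)\in\{M_-,M_+\}$. Choose $\varphi\in C_c^\infty(\R^3)$ with $\int v_1\varphi\,(M_+-M_-)\ne0$. Since $\int v_1\varphi f\,dv$ belongs to $W^{1,1}(I)$, $f$ is constant on $I$. The convergence of the densities in $L^1(I)$ and the moment bounds give the strong convergence with weights.
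\end{proof}

\subsection{Locating the shock}
Put $\bar\rho_j(y)=\int_y^{y+1}\rho_j\,dx$, a continuous function, and let
\[
\mathcal Y_j=\{y\in[L_j/6,5L_j/6]:\bar\rho_j(y)=\rho_m\}.
\]
There is $c>0$ such that $\int_y^{y+1}D_j\ge c$ for all large $j$ and all $y\in\mathcal Y_j$. Otherwise Proposition \ref{limits}(b) would give $\rho_m\in\{\rho_-,\rho_+\}$. Since $\int D_j\le D_0$, the set $\mathcal Y_j$ is covered by a bounded number of intervals of length two. Along a subsequence, it therefore splits into a fixed number of clusters. Their diameters are at most some $d$, and their mutual distances tend to infinity.

By Proposition \ref{step} there are points $p_j^-\in[L_j/5,L_j/4]$ and $p_j^+\in[3L_j/4,4L_j/5]$, at distance at least $\sqrt{L_j}$ from $\mathcal Y_j$, with
\[
\bar\rho_j(p_j^-)<\rho_m<\bar\rho_j(p_j^+).
\]
The sign of $\bar\rho_j-\rho_m$ is constant between consecutive clusters. So it passes from negative to positive across some cluster lying between $p_j^-$ and $p_j^+$. Choose $y_j$ in that cluster, and let $f\in\mathcal S$ be a limit of $f_j(\cdot+y_j)$. Then
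\begin{equation}\label{sides}
\int_y^{y+1}\rho\,dx\le\rho_m\quad(y<-d),\qquad\int_y^{y+1}\rho\,dx\ge\rho_m\quad(y>d).
\end{equation}

Let $x_n\to\pm\infty$. Since $D(f)$ is integrable, Proposition \ref{limits}(b) applies to $f(\cdot+x_n)$ on $[0,1]$. A subsequence converges, with all weights, to $M_-$ or to $M_+$, and \eqref{sides} shows that the limit is $M_\pm$. This proves (ii). If $D(f)$ vanished identically, Proposition \ref{limits}(b) would make $f$ constant, which contradicts (ii). So (i) holds, and Theorem \ref{thmL} is proved.

In the Boltzmann case the upper bound in (iii) follows from \eqref{total} and Proposition \ref{limits}(a). Finally, wherever $D(f(x))<\infty$, the sets $\{F=0\}$ and $\{F'=0\}$ agree up to a null set. The function $e^{-|v|^2}\ind_{f(x,v)>0}$ then satisfies the relation $F'=F$, so it is a Maxwellian. Hence $f>0$ almost everywhere, and Theorem \ref{thmB} is proved. \qed

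\section*{Appendix: Carleman's bounds and the end states}

\subsection*{Proof of \eqref{carl}}
By the pre-post change of variables, $G(f,f)$ is a superposition, with weight $F\,dv\,dv_*$, of uniform measures of mass $4\pi|z|$ on spheres of radius $|z|/2$. Each of these has Newtonian potential at most $8\pi$. Its projection on any line has density at most $4\pi$. This gives the first bound. The second follows from Carleman's representation
\[
G(g,g)(v)=4\int_{\R^3}\frac{g(v')}{|v-v'|}\Big(\int_{v+(v'-v)^\perp}g\Big)dv' .
\]

\subsection*{The Rankine--Hugoniot states}
The fluxes of $M(\rho,u,T)$ are
\[
J=\rho u,\qquad P=\rho(u^2+T),\qquad E=\rho u(u^2+5T).
\]
Hence $4Ju^2-5Pu+E=0$, and a root $u$ determines $\rho$ and $T$. For $\J=\J_-$ the second root gives
\[
u_+=\frac{u_-^2+5T_-}{4u_-}<u_-,\qquad\rho_+=\frac{\rho_-u_-}{u_+}>\rho_-,\qquad T_+=\frac{u_+(3u_-^2-T_-)}{4u_-}>0 .
\]
The inequality $S_+>S_-$ is the classical increase of entropy across a compressive shock \cite{CF}. Since $M_+$ and $M_-$ have the same fluxes,
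\[
\Psi(M_+)=\int v_1\big(M_+\log M_+-M_-\log M_-\big)=-\rho_-u_-(S_+-S_-).
\]
The two roots are simple. So for $\J$ near $\J_-$ there are exactly two axisymmetric Maxwellians with fluxes $\J$, one near $M_-$ and one near $M_+$.

For $M=M(\rho,u,T)$ a direct computation gives
\[
\Psi(M)=u\int\Big(M\log\frac M{M_-}-M+M_-\Big)dv+(u-u_-)\Big(\frac{\rho T}{T_-}-\rho_-\Big).
\]
Write $\rho=\rho_-(1+p_1)$, $u=u_-+\sqrt{T_-}\,p_2$ and $T=T_-(1+p_3)$. With $N=\frac12p_1^2+\frac12p_2^2+\frac34p_3^2$, we find
\[
\Psi(M)=\rho_-\big(u_-N+\sqrt{T_-}\,p_2(p_1+p_3)\big)+O(|p|^3).
\]
Now $|p_2(p_1+p_3)|\le\sqrt{5/3}\,N$ and $u_->\sqrt{5T_-/3}$. Therefore $\Psi(M)>0$ for all $M\ne M_-$ near $M_-$. Also $JE-P^2=\rho_-^2T_-(3u_-^2-T_-)>0$ at $\J_-$.

We may thus fix $\delta_0>0$ with two properties. First, $J$, $P$, $E$ and $JE-P^2$ are positive whenever $|\J-\J_-|\le2\delta_0$. Second, for $M=M(\rho,u,T)$,
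\begin{equation}\label{select}
|\J(M)-\J_-|\le\delta_0,\quad\rho\le\tfrac12(\rho_m+\rho_+),\quad\Psi(M)\le0\quad\Longrightarrow\quad M=M_- .
\end{equation}

\end{document}
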